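\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs,hyperref}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{{\bf 1}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\F}{\mathscr F}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathsf T}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Averaging beyond Dalang's condition]{Averaging the stochastic wave equation beyond Dalang's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the wave equation on $\R^d$, $d\ge2$, with Lipschitz multiplicative noise. The noise is white in time, and in space it is either white or has covariance $|x|^{-\beta}$ with $\beta\ge2$, so that no function-valued solution exists. We mollify the noise and attenuate it so that the solution stays of order one. As the mollification is removed, the solution becomes locally Gaussian, and its local spectrum solves a nonlinear kinetic equation. This holds in every dimension, for all times, for every strength of the coupling and for non-constant initial data. We also identify the Gaussian fluctuations around this limit, with convergence in total variation for spatial averages of nonlinear observables.
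\end{abstract}

\maketitle

\section{Introduction}

This article concerns the stochastic wave equation
\begin{equation}\label{SWE}
\frac{\partial^2u}{\partial t^2}=\Delta u+\sigma(u)\dot W_0
\end{equation}
on $\R_+\times\R^d$, $d\ge2$. The function $\sigma:\R\to\R$ is Lipschitz, and the centered Gaussian noise has covariance
\[
\E[\dot W_0(t,x)\dot W_0(s,y)]=\delta_0(t-s)\gamma_0(x-y),\qquad
\gamma_0(x)=\begin{cases}|x|^{-\beta},&0<\beta<d,\\ \delta_0(x),&\beta=d.\end{cases}
\]
Thus $\beta=d$ stands for space-time white noise. Dalang's condition reads $\beta<2$. Under this condition \eqref{SWE} has a function-valued solution \cite{Dal,DM,CD}, and its spatial averages are asymptotically Gaussian. For $d=2$ the latter result is due to Bola\~nos Guerrero, Nualart and Zheng \cite{BNZ}. For $\beta\ge2$ the stochastic convolution has infinite variance even when $\sigma$ is a nonzero constant. We treat the whole of this remaining range, and fix
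\[
2\le\beta\le d .
\]

Let $\rho\in C_c^\infty(\R^d)$ be an even probability density and $\rho_\e=\e^{-d}\rho(\cdot/\e)$ for $0<\e\le\frac12$. We replace $W_0$ by
\[
W_\e=\lambda_\e\,\rho_\e*W_0,\qquad \lambda_\e^2=\theta_\e\e^{\beta-2},\qquad
\theta_\e=\begin{cases}1,&\beta>2,\\ 1/\log(1/\e),&\beta=2.\end{cases}
\]
With this intensity the stochastic convolution has variance of order one. Any further coupling constant can be absorbed into $\sigma$. Let $u_\e$ be the mild solution,
\begin{equation}\label{mild}
u_\e(t)=m(t)+\int_0^tG_{t-s}*\big(\sigma(u_\e(s))\,W_\e(ds)\big),
\end{equation}
where $G$ is the fundamental solution and $m$ is the free wave with the given initial data. We allow any $m\in C(\R_+;L^2_{\rm loc}(\R^d))$. The data $u(0)=1$, $\partial_tu(0)=0$ of \cite{BNZ} give $m\equiv1$. The solution oscillates on vanishing scales with an amplitude of order one, and these oscillations feed back through $\sigma$. So we ask, as $\e\to0$:
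\[
\text{\it what is the law of $u_\e$ near a point, and how do its averages fluctuate?}
\]
Theorems \ref{MAIN} and \ref{CLT} answer the two questions. Earlier work is discussed in Remark \ref{lit}.

\medskip
\noindent{\bf Notation.} (1) Constants implied by $\lesssim$ do not depend on $\e$. We write $B_R=\{|x|<R\}$, $\|\cdot\|_p$ for the norm of $L^p(\R^d)$, and $\wh g(\xi)=\int e^{-\ii x\cdot\xi}g(x)dx$.

(2) Put $\gamma=\rho*\rho*\gamma_0$. Then $\gamma(x)=\int e^{\ii x\cdot\xi}f(\xi)d\xi$ with $f(\xi)=c_\beta|\xi|^{\beta-d}\wh\rho(\xi)^2$. The constant $c_\beta>0$ depends only on $\beta$ and $d$, and it equals $(2\pi)^{-d}$ when $\beta=d$.

(3) A \emph{pattern} is a list of points $p_1,\dots,p_N\in\R^d$ that depend on $\e$ and tend to $0$. If $\beta>2$, we require $p_j=\e z_j$ with fixed $z_j$. If $\beta=2$, we require that the limits
\[
\alpha_{jl}=\lim_{\e\to0}\frac{\log(\e+|p_j-p_l|)}{\log\e}\in[0,1]
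\]
exist. The space of frequencies $\Xi$, the direction $\omega_\xi$ of $\xi\in\Xi$, and the weights $A_{jl}$ are as follows:
\begin{align*}
\beta>2:&\quad \Xi=\R^d\setminus\{0\},&&\omega_\xi=\xi/|\xi|,&&A_{jl}(\xi)=\cos\big(\xi\cdot(z_j-z_l)\big);\\
\beta=2:&\quad \Xi=[0,1]\times\mathbb S^{d-1},&&\omega_{(\alpha,\omega)}=\omega,&&A_{jl}(\alpha,\omega)=\1_{\{\alpha<\alpha_{jl}\}}.
\end{align*}
We equip $\Xi$ with Lebesgue measure, or with its product with surface measure. The point $\xi$ represents the frequency $\xi/\e$, and $(\alpha,\omega)$ represents $\e^{-\alpha}\omega$. For $0\le n\in L^1(\Xi)$, let $g^n$ be the centered Gaussian vector in $\R^N$ with
\[
\E[g^n_jg^n_l]=\int_\Xi A_{jl}(\xi)n(\xi)d\xi .
\]
If $a\in\R$, then $a+g^n$ denotes $(a+g_j^n)_{j\le N}$.

(4) An \emph{observable} consists of a pattern, a bounded measurable function $\phi$ with compact support, and a function $F:\R^N\to\R$ with $|F(y)-F(y')|\lesssim(1+|y|+|y'|)|y-y'|$. For functions $w(x)$, $a(x)$ and $n(x,\xi)$, we set
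\begin{align*}
X_\e(w)&=\int\phi(x)F\big(w(x+p_1),\dots,w(x+p_N)\big)dx,\\
\Lambda(a,n)&=\int\phi(x)\,\E F\big(a(x)+g^{n(x)}\big)dx .
\end{align*}

\medskip
For a two-point pattern, consider $\E[\sigma(a+g^n_1)\sigma(a+g^n_2)]$. We call it $\Gamma_z(a,n)$ if $\beta>2$ and $z_2-z_1=z$, and $\Gamma_\alpha(a,n)$ if $\beta=2$ and $\alpha_{12}=\alpha$. In the first case Bochner's theorem gives a finite measure $S$ with $\Gamma_z(a,n)=\int e^{\ii z\cdot\eta}S(d\eta)$. Define
\[
\Q(a,n)(\xi)=\begin{cases}
\dfrac{(f*S)(\xi)}{2|\xi|^2},&\beta>2,\\[2mm]
\frac12c_\beta\,\Gamma_\alpha(a,n),&\beta=2<d,\quad \xi=(\alpha,\omega),\\[1mm]
\frac12c_\beta\,\Gamma_1(a,n),&\beta=2=d.
\end{cases}
\]
The limit is governed by the kinetic equation
\begin{equation}\label{kin}
\partial_tn+\omega_\xi\cdot\nabla_xn=\Q\big(m(t,x),n(t,x,\cdot)\big)(\xi),\qquad n(0)=0 .
\end{equation}
We understand it as $n=\mathcal Tn$, where
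\begin{equation}\label{defT}
(\mathcal Tn)(t,x,\xi)=\int_0^t\Q\big(m(s,y),n(s,y,\cdot)\big)(\xi)\Big|_{y=x-(t-s)\omega_\xi}ds .
\end{equation}
Some statements use the following extra hypothesis.

\smallskip
\noindent{\bf (H)} $d\le3$, and $m$ is bounded and uniformly continuous on each strip $[0,T]\times\R^d$.
\smallskip

Our main result is the following.

\begin{theorem}\label{MAIN}
Let $d\ge2$, $2\le\beta\le d$, and let $\sigma$ be Lipschitz.

{\rm(i)} Equation \eqref{kin} has a unique solution $n\ge0$ such that $\int_{B_R\times\Xi}n(t)$ is locally bounded in $t\in\R_+$ for every $R$.

{\rm(ii)} For every $t\ge0$ and every observable,
\[
X_\e(u_\e(t))\xrightarrow{\e\to0}\Lambda\big(m(t),n(t)\big)\quad\text{in }L^1(\Omega).
\]

{\rm(iii)} Under {\bf(H)}, the covariance of $g^{n(t,x)}$ has a version that is continuous in $x$. With this version, at every point $(t,x)$,
\[
\big(u_\e(t,x+p_1),\dots,u_\e(t,x+p_N)\big)\xrightarrow{\rm law}m(t,x)+g^{n(t,x)} .
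\]
\end{theorem}

\begin{remark}
(1) Take planar white noise and $m\equiv1$. Then $u_\e(t,x)$ converges in law to $\mathcal N(1,V(t))$, where, with $\zeta\sim\mathcal N(0,1)$,
\[
V'(t)=\frac1{4\pi}\E\Big[\sigma\big(1+\sqrt{V(t)}\,\zeta\big)^2\Big],\qquad V(0)=0 .
\]
Two values at distance $\e^\alpha$, $0<\alpha\le1$, have limiting covariance $\alpha V(t)$. For $\sigma(u)=\kappa u$ we get $V(t)=e^{\kappa^2t/(4\pi)}-1$. In particular, there is no critical value of $\kappa$.

(2) For $\beta>2$ and $m\equiv1$, equation \eqref{kin} says that the local covariance $C(t,z)=\int\cos(\xi\cdot z)n(t,\xi)d\xi$ solves
\[
\partial_tC=\tfrac12(-\Delta_z)^{-1}\big[\gamma(z)\,\Gamma_z\big].
\]
Here $\Gamma_z$ is a function of $C(t,0)$ and $C(t,z)$.

(3) The function $u_\e(\e t,\e x)$ solves the equation with the fixed covariance $\gamma$ and noise strength $\sqrt{\e\theta_\e}$. So Theorem \ref{MAIN} is also a long-time result for weak noise of fixed correlation length.
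\end{remark}

To describe the fluctuations, evaluate $\Gamma$ at $(m(s,y),n(s,y,\cdot))$ and put
\[
\nu(s,y)=\begin{cases}
\E\,\sigma\big(m(s,y)+g_1^{n(s,y)}\big),&\beta<d,\\
\big(\int\gamma(z)\Gamma_z\,dz\big)^{1/2},&\beta=d\ge3,\\
\Gamma_1^{1/2},&\beta=d=2.
\end{cases}
\]
Let $\mathcal B_s(\varphi,\psi)=\langle\nu(s)\varphi,\gamma_0*(\nu(s)\psi)\rangle$, where $\langle\cdot,\cdot\rangle$ is the pairing of $L^2(\R^d)$. Let $U$ be the distribution-valued Gaussian solution of
\[
\partial_t^2U=\Delta U+\nu\dot W_0,\qquad U(0)=\partial_tU(0)=0.
\]
Given an observable and a time $t$, we write $\Lambda[m]=\Lambda(m(t),n(t))$, viewed as a functional of $m$ through \eqref{kin}. For $\psi\in L^2(\R^d)$, let $h^{s,\psi}(r)=\1_{\{r\ge s\}}G_{r-s}*\psi$.

\begin{theorem}\label{CLT}
{\rm(i)} In the setting of Theorem \ref{MAIN}, let $\phi\in C_c^\infty(\R^d)$. Then the process $\lambda_\e^{-1}\langle u_\e(\cdot)-m(\cdot),\phi\rangle$ converges in law in $C(\R_+;\R)$ to $\langle U(\cdot),\phi\rangle$. The convergence holds jointly for finitely many $\phi$.

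{\rm(ii)} Fix $t>0$ and an observable. Suppose that $\sigma$ and $F$ have bounded and uniformly continuous first derivatives, and that either $\sigma$ is bounded or {\bf(H)} holds. Then for each $s\le t$ there is a compactly supported $\Theta_s\in H^1(\R^d)$ with
\[
\langle\Theta_s,\psi\rangle=\frac d{d\tau}\Big|_{\tau=0}\Lambda[m+\tau h^{s,\psi}],\qquad\psi\in L^2(\R^d).
\]
The variance of $Y_\e=\lambda_\e^{-1}\big(X_\e(u_\e(t))-\E X_\e(u_\e(t))\big)$ converges to
\[
\Sigma^2=\int_0^t\mathcal B_s(\Theta_s,\Theta_s)\,ds .
\]
If $\Sigma>0$, then $d_{\rm TV}\big(Y_\e,\mathcal N(0,\Sigma^2)\big)\to0$.
\end{theorem}

\begin{remark}
(1) The limit in (ii) is the linear response of the kinetic equation to the field $U$. Take $m\equiv1$, $F(y)=y$, $p_1=0$ and $\phi=\1_{B_R}$. Then $\lambda_\e Y_\e=\int_{B_R}(u_\e(t,x)-1)dx$ is the average studied in \cite{BNZ}, and $\Theta_s=G_{t-s}*\1_{B_R}$. In this case $\Sigma>0$ whenever $\sigma(1)\ne0$, because $\nu(s)^2\to\sigma(1)^2$ as $s\to0$. The function $\nu$ plays the role of $\E[\sigma(u(s,0))]$ in \cite[Theorem 1.1]{BNZ}, but it is now determined by a closed deterministic equation.

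(2) We do not prove rates of convergence. For $d\ge4$ the local law is obtained only in the averaged form of Theorem \ref{MAIN}(ii).
\end{remark}

\begin{remark}\label{lit}
Central limit theorems for spatial averages were first proved by the Malliavin--Stein method for the heat equation \cite{HNV}. For waves, they were obtained in \cite{DNZ} for $d=1$, in \cite{BNZ} for $d=2$, and by Ebina \cite{Eb1,Eb2} for $d\ge3$. Recent work treats drifts \cite{BS} and measurable observables \cite{LM}. These results concern a fixed noise for which the equation is well posed.

Beyond Dalang's condition, the closest results are for the heat equation. In the plane, the linear equation has a log-normal one-point limit below a critical coupling, and a degenerate limit above it \cite{CSZ}. Dunlap and Gu \cite{DG} described the nonlinear subcritical limit by a forward-backward SDE, and Tao \cite{Tao} found its Gaussian fluctuations. For $d\ge3$, Gaussian fluctuations at small coupling are proved in \cite{GRZ,GL}. Theorem \ref{MAIN} shows that waves behave differently: the local law is Gaussian and no smallness is needed. For planar waves with \emph{additive} white noise and a nonlinear drift, see \cite{GKO} for renormalization and \cite{OOR} for logarithmic attenuation.

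Linear kinetic equations are classical for waves in weak random media \cite{RPK,EY}. A Gaussian limit for the linear random Schr\"odinger equation is proved in \cite{BKR}. A nonlinear kinetic equation was derived for the cubic Schr\"odinger equation by Deng and Hani \cite{DH}, by diagrammatic methods. Our setting is different, since a noise that is white in time supplies martingales. We know of no earlier derivation of a nonlinear kinetic equation from \eqref{SWE}.
\end{remark}

The proof of Theorem \ref{MAIN} has three steps.

\smallskip
\noindent({\bf S1}) The Picard iterates of \eqref{mild} converge in mean square, uniformly in $\e$. Those of \eqref{kin} converge in the Hellinger distance. It is therefore enough to pass to the limit in one stochastic convolution. Ebina \cite{Eb1,Eb2} uses a Picard approximation in a similar way, uniformly in the size of the averaging ball.

\smallskip
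\noindent({\bf S2}) The value of a stochastic convolution at $x$ is the terminal value of a martingale. Its bracket averages the two-point products of the integrand over a thin neighbourhood of the backward light cone of $x$. We show that this averaging turns weak convergence of the products into strong convergence of the bracket, as a function of $x$.

\smallskip
\noindent({\bf S3}) The martingales attached to different points are almost orthogonal. Hence the spatial average of their exponential martingales is almost constant. Together with ({\bf S2}), this gives Gaussian local statistics.

\smallskip
Step ({\bf S2}) rests on the next lemma, which is a relative of the velocity averaging lemmas of \cite{GLPS}. What matters is that the convergence is uniform in $k$. This removes the need for any pointwise bound on $G$, which is not a measure when $d\ge4$.

\begin{lemma}\label{OSC}
Let $d\ge2$, $r>0$, and let $a,b\in L^2(\R^d)$ be real. For $h>0$ and $p,k,z\in\R^d$, put
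\begin{align*}
I_{h,p}(k)&=\int a(\xi)b(\xi-hk)\,e^{\ii\xi\cdot p/h}\sin\frac{r|\xi|}h\,\sin\frac{r|\xi-hk|}h\,d\xi,\\
I^z(k)&=\frac12\int a(\xi)b(\xi)\,e^{\ii\xi\cdot z}\cos\Big(rk\cdot\frac\xi{|\xi|}\Big)d\xi .
\end{align*}
Then $I^z(k)\to0$ as $|k|\to\infty$. Suppose that $h\to0$ and $p\to0$. Uniformly in $k$, we have $I_{h,p}\to I^z$ if $p/h\to z$, and $I_{h,p}\to0$ if $|p|/h\to\infty$.
\end{lemma}

Section \ref{sec2} contains the preliminary estimates. Section \ref{sec3} deduces Theorem \ref{CLT} from Theorem \ref{MAIN}. Section \ref{sec4}, which does not use Section \ref{sec3}, proves Theorem \ref{MAIN} and Lemma \ref{OSC}.

\section{Preliminaries}\label{sec2}

Throughout this section we fix a time horizon $T$, on which the constants may depend.

\subsection{Truncations of the fundamental solution and of the noise}\label{sub21}

The distribution $G_r$ is supported in $\overline{B_r}$, and $\wh G_r(\xi)=\sin(r|\xi|)/|\xi|$. So $|\wh G_r(\xi)|\le T\wedge|\xi|^{-1}$ for $r\le T$. Let $\T_q$ denote the Fourier multiplier with a real even symbol $q$. Put
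\[
[g,q]=\sup_{\eta\in\R^d}\,(2\pi)^{-d}\int g(\xi)^2q(\xi-\eta)^2d\xi,\qquad q_{(h)}(\xi)=h^{(d-2)/2}q(h\xi).
\]
In Fourier variables, the operator $e\mapsto\T_g(Z\,\T_qe)$ has kernel $(2\pi)^{-d}g(\xi)\wh Z(\xi-\xi')q(\xi')$. Its Hilbert--Schmidt norm therefore satisfies
\begin{equation}\label{HS}
\|\T_gZ\T_q\|_{\rm HS}^2\le[g,q]\,\|Z\|_2^2 .
\end{equation}
If $d\ge3$ and $\varkappa>d/(d-2)$, scaling and H\"older's inequality give, uniformly in $h$,
\begin{equation}\label{scal}
\big[|\xi|^{-1},q_{(h)}\big]\lesssim\|q^2\|_1+\|q^2\|_\varkappa,\qquad
\big[|\xi|^{-1}\1_{\{|\xi|>M/h\}},q_{(h)}\big]\lesssim M^{-2}\|q^2\|_1 .
\end{equation}

From now on we take
\[
q_0(\xi)=\sqrt{(2\pi)^dc_\beta}\,|\xi|^{(\beta-d)/2},\qquad q=q_0\wh\rho,\qquad q_\e=\sqrt{\theta_\e}\,q_{(\e)} .
\]
Then $q_\e^2$ is the Fourier transform of the spatial covariance of $W_\e$.

Let $M\ge2$ and $J=\lfloor\log_2(1/\e)\rfloor$. We define a finite family of truncated kernels $G^\iota$ and symbols
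\[
q^\iota=\sqrt{\theta_\e}\;\wt q_{(h_\iota)},
\]
where $\wt q$ is a Schwartz function that does not depend on $\e$ or $\iota$. There are three cases.

\smallskip
\noindent{\bf(a)} $\beta>2$. There is one index, with $h_\iota=\e$ and $\wh G^\iota_r=\wh G_r\1_{\{|\xi|\le M/h_\iota\}}$. We take $\wt q=\chi_Mq$. Here $0\le\chi_M\le1$ is smooth and radial, vanishes near $0$, and equals $1$ outside $B_{1/M}$.

\smallskip
\noindent{\bf(b)} $\beta=2<d$. The indices are $\iota=0,\dots,J-1$, with $h_\iota=2^{-\iota}$ and $G^\iota$ as in {\bf(a)}. We take $\wt q=\chi_Mq_0$. Here $0\le\chi_M\le1$ is smooth, radial and supported in $\{1<|\xi|<2\}$, and it tends to $1$ on this set as $M\to\infty$.

\smallskip
\noindent{\bf(c)} $\beta=2=d$. There is one index, with $h_\iota=\e$, $\wh G^\iota_r=\wh G_r\1_{\{1\le|\xi|<2^J\}}$ and $\wt q=q$.

\smallskip
The symbols $q^\iota$ have disjoint supports. We write $\wt f=(2\pi)^{-d}\wt q^{\,2}$ and $\wt\gamma(x)=\int e^{\ii x\cdot\xi}\wt f(\xi)d\xi$.

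\begin{lemma}\label{trunc}
We have $\sup_{r\le T}[\wh G_r,q_\e]\lesssim1$. The quantity
\[
\delta(M,\e)=\sup_{r\le T}\Big(\big[\wh G_r,q_\e-\textstyle\sum_\iota q^\iota\big]+\sum_\iota\big[\wh G_r-\wh G^\iota_r,q^\iota\big]\Big)
\]
is bounded, and $\lim_{M\to\infty}\limsup_{\e\to0}\delta(M,\e)=0$. For fixed $M$,
\begin{equation}\label{small}
\sup_{r\le T}\sum_\iota\theta_\e h_\iota^{d-2}\|G^\iota_r\|_2^2\lesssim1,\qquad
\sum_\iota\|q^\iota\|_\infty^2\xrightarrow{\e\to0}0 .
\end{equation}
\end{lemma}

\begin{proof}
{\bf(a)} Since $\beta>2$, we have $q^2\in L^1\cap L^\varkappa$ for some $\varkappa>d/(d-2)$. Apply \eqref{scal} to $q$, to $(1-\chi_M)q$ and to $\chi_Mq$. Moreover $\|G_r^\iota\|_2^2\lesssim(M/h_\iota)^{d-2}$ and $\|q^\iota\|_\infty^2\lesssim\e^{d-2}$.

{\bf(b)} The bracket $[g,\cdot]$ is subadditive over disjoint supports. The part of $q_\e$ on $\{|\xi|<1\}$ contributes $O(\theta_\e)$, because $|\wh G_r|\le T$. The part on $\{|\xi|\ge2^J\}$ contributes $O(\theta_\e)$ by \eqref{scal}. On the shell $\{2^\iota\le|\xi|<2^{\iota+1}\}$ we have
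\[
q_\e=\sqrt{\theta_\e}\,\big(q_0\,\wh\rho(\e2^\iota\cdot)\big)_{(h_\iota)} .
\]
By \eqref{scal}, this shell contributes $O(\theta_\e)$ to $[\wh G_r,q_\e]$. It contributes at most $C\theta_\e(\e2^\iota+o_M(1))$ to $\delta(M,\e)$, where $o_M(1)\to0$ as $M\to\infty$ uniformly in $\e$ and $\iota$. Now sum over $\iota$ and use $\theta_\e J\lesssim1$. For \eqref{small}, use the bound on $\|G^\iota_r\|_2$ from {\bf(a)} and $\sum_\iota h_\iota^{d-2}\lesssim1$.

{\bf(c)} Here $\|q_\e\|_\infty^2=\theta_\e$ and $\|q_\e\|_2^2\lesssim\theta_\e\e^{-2}$. So the regions $\{|\xi|<1\}$ and $\{|\xi|\ge2^J\}$ of $\wh G_r$ each contribute $O(\theta_\e)$. Finally, $\|G_r^\iota\|_2^2\lesssim J$.
\end{proof}

\subsection{Stochastic convolutions and Malliavin calculus}\label{sub22}

We realize $W_\e=\T_{q_\e}W$, where $W$ is a cylindrical Wiener process on $L^2(\R^d)$ with filtration $(\F_t)$. For a predictable $Z\in L^2(\Omega\times[0,T]\times\R^d)$, define the $L^2(\R^d)$-valued integrals
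\begin{align*}
\G_\e Z(t)&=\int_0^tG_{t-s}*\big(Z_s\,\T_{q_\e}dW_s\big),\\
\G^M_\e Z(t)&=\sum_\iota\int_0^tG^\iota_{t-s}*\big(Z_s\,\T_{q^\iota}dW_s\big).
\end{align*}
Integrals driven by different $q^\iota$ are orthogonal. Thus It\^o's isometry, \eqref{HS} and Lemma \ref{trunc} give
\begin{align}
\E\|\G_\e Z(t)\|_2^2&\lesssim\int_0^t\E\|Z_s\|_2^2ds,\label{iso}\\
\E\|(\G_\e-\G_\e^M)Z(t)\|_2^2&\le2\delta(M,\e)\int_0^t\E\|Z_s\|_2^2ds .\label{appr}
\end{align}
If $Z$ is bounded, then $\G_\e^MZ(t,x)$ is, for every $x$, the terminal value of a continuous martingale. By \eqref{small} its bracket is bounded. Hence, for fixed $M$,
\begin{equation}\label{four}
\sup_{\e,\,t\le T,\,x}\E|\G_\e^MZ(t,x)|^4\le C_M\|Z\|_\infty^4 .
\end{equation}

Because of the support of $G$, the operator $\G_\e$ extends to locally square integrable $Z$, and
\begin{equation}\label{loc}
\E\|\G_\e Z(t)\|_{L^2(B_{R-t})}^2\lesssim\int_0^t\E\|Z_s\|^2_{L^2(B_{R-s})}ds .
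\end{equation}
Set $u_\e^{(0)}=m$ and $u_\e^{(j+1)}=m+\G_\e\sigma(u_\e^{(j)})$. Iterating \eqref{loc} shows that \eqref{mild} has a unique predictable solution that is locally bounded in mean square. It also shows that, for every $R$,
\begin{equation}\label{pic}
\sup_{\e,\,t\le T}\E\|u_\e(t)\|^2_{L^2(B_R)}<\infty,\qquad
\sup_{\e,\,t\le T}\E\|u_\e(t)-u_\e^{(j)}(t)\|_{L^2(B_R)}^2\xrightarrow{j\to\infty}0 .
\end{equation}

Under {\bf(H)}, we use the version of $u_\e$ given by the Dalang--Walsh random field solution \cite{Dal,DQ}. In this case $G_r$ is a nonnegative measure and $\gamma\ge0$. The squared norm of $G_r$ for the covariance of $W_\e$ is at most $[\wh G_r,q_\e]\lesssim1$. So the inequalities of Burkholder, Minkowski and Gronwall yield
\begin{equation}\label{mom}
\sup_{\e,\,t\le T,\,x}\E|u_\e(t,x)|^p<\infty\qquad\text{for all }p<\infty .
\end{equation}
If $u_\e'$ is the solution for another $m'$ satisfying {\bf(H)}, the same inequalities give
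\begin{equation}\label{stab}
\sup_{\e,\,t\le T,\,x}\E|u_\e(t,x)-u_\e'(t,x)|^2\lesssim\sup_{[0,T]\times\R^d}|m-m'|^2 .
\end{equation}

Let $D$ be the Malliavin derivative with respect to $W$; see \cite{Nua}. Let $Y\in\mathbb D^{1,2}$ be centered, and put $v_s=\E[D_sY|\F_s]$. The Clark--Ocone formula says that $Y=\int\langle v_s,dW_s\rangle$. By duality, $\E Y^2=\E\int\langle D_sY,v_s\rangle ds$. For $\Sigma>0$, Stein's method gives
\begin{equation}\label{stein}
d_{\rm TV}\big(Y,\mathcal N(0,\Sigma^2)\big)\le\frac2{\Sigma^2}\,\E\Big|\Sigma^2-\int\langle D_sY,v_s\rangle ds\Big| .
\end{equation}
This is the bound of \cite[Section 5.1]{NP} and \cite[Section 2]{HNV}, before the Cauchy--Schwarz inequality is applied. The Clark--Ocone integrand is used in this way in \cite{CKNP}.

\section{Gaussian fluctuations around the kinetic limit}\label{sec3}

In this section we assume Theorem \ref{MAIN} and write $Z_s=\sigma(u_\e(s))$.

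\subsection{The limiting covariance}

Put $\gamma^\e=\rho_\e*\rho_\e*\gamma_0$, so that $\T_{q_\e}^2\psi=\lambda_\e^2\gamma^\e*\psi$. The kernels $\gamma^\e$ are bounded in $L^1_{\rm loc}$. Hence, for $\psi$ supported in a fixed ball $B$,
\begin{equation}\label{young}
\|\gamma^\e*\psi\|_{L^p(B)}\lesssim\|\psi\|_p,\qquad1\le p\le\infty .
\end{equation}

\begin{lemma}\label{cov}
For $s\ge0$ and $\varphi,\psi\in C_c(\R^d)$,
\[
\langle\varphi Z_s,\gamma^\e*(\psi Z_s)\rangle\to\mathcal B_s(\varphi,\psi)\quad\text{in }L^1(\Omega).
\]
\end{lemma}

\begin{proof}
If $\beta=d$, the left side equals
\[
\int\gamma(z)\int\varphi(y)\psi(y+\e z)Z_s(y)Z_s(y+\e z)\,dy\,dz .
\]
By \eqref{pic}, we may replace $\psi(y+\e z)$ by $\psi(y)$. Then apply Theorem \ref{MAIN}(ii) with the pattern $(0,\e z)$, and use dominated convergence in $z$.

If $\beta<d$, the left side equals
\[
c_\beta\int\wh{\varphi Z_s}(\xi)\,\overline{\wh{\psi Z_s}(\xi)}\,|\xi|^{\beta-d}\,\wh\rho(\e\xi)^2d\xi .
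\]
The region $|\xi|>K$ contributes $O(K^{\beta-d})$ in $L^1(\Omega)$. For fixed $\xi$, Theorem \ref{MAIN}(ii) gives $\wh{\varphi Z_s}(\xi)\to\wh{\varphi\nu(s)}(\xi)$ in probability. The square of this random variable is at most $C\int|\varphi|Z_s^2$, which converges in $L^1(\Omega)$ by the same theorem. So the convergence holds in $L^2(\Omega)$, with a bound that is uniform in $\xi$. The same is true for $\psi$, and dominated convergence on $\{|\xi|\le K\}$ finishes the proof.
\end{proof}

\subsection{Convergence of the fluctuation field}

We prove Theorem \ref{CLT}(i). Put $U_\e=\lambda_\e^{-1}(u_\e-m)$. Given $t_j\le T$ and $\phi_j\in C_c^\infty$, let $\psi_s=\sum_j\1_{\{s\le t_j\}}G_{t_j-s}*\phi_j$. Then
\[
\sum_j\langle U_\e(t_j),\phi_j\rangle=\lambda_\e^{-1}\int_0^T\langle\T_{q_\e}(\psi_sZ_s),dW_s\rangle .
\]
By Lemma \ref{cov} and \eqref{young}, the bracket of this continuous martingale converges in $L^1(\Omega)$ to the constant $\int_0^T\mathcal B_s(\psi_s,\psi_s)ds$. This constant is the variance of $\sum_j\langle U(t_j),\phi_j\rangle$. The martingale central limit theorem gives convergence of the finite-dimensional distributions.

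The map $t\mapsto\1_{\{t\ge s\}}G_{t-s}*\phi$ is Lipschitz in the supremum norm, uniformly in $s$. Hence $\E\langle U_\e(t)-U_\e(t'),\phi\rangle^2\lesssim|t-t'|^2$ on $[0,T]$. Tightness follows from Kolmogorov's criterion. \qed

\subsection{Convergence in total variation}

We prove Theorem \ref{CLT}(ii). Let $\phi$ be supported in $B_R$, and let $\e$ be so small that all $|p_j|\le1$. Put $B=B_{R+t+2}$ and write $u=u_\e$. Since $\sigma$ is bounded or \eqref{mom} holds,
\begin{equation}\label{Zp}
\sup_{\e,\,s\le t}\E\|Z_s\|_{L^p(B)}^p<\infty\qquad\text{for all }p<\infty .
\end{equation}
Moreover $\nu$ is bounded on $[0,t]\times\R^d$. Indeed $\nu^2\le\E\sigma(m+g_1^n)^2$, and the right side is the weak limit of the bounded functions $\E Z_s^2$.

\medskip
\noindent{\bf Step 1.} \emph{The linearized equation.} Fix $s\le t$ and an $\F_s$-measurable $\psi\in L^2(\Omega;L^2(\R^d))$. Let $w$ solve
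\begin{equation}\label{lin}
w=h^{s,\psi}+\G_\e\big(\sigma'(u)w\big).
\end{equation}
It vanishes before time $s$. Define
\[
L^\e_s(\psi)=\sum_j\int\phi(x)\,\partial_jF\big(u(t,x+p_1),\dots,u(t,x+p_N)\big)\,w(t,x+p_j)\,dx .
\]
The map $L_s^\e$ is linear, and it commutes with multiplication by indicators of events in $\F_s$. By \eqref{loc}, $L_s^\e(\psi)=L_s^\e(\1_B\psi)$. Since $|\wh G_r(\xi)|\lesssim(1+|\xi|)^{-1}$, the bound \eqref{iso} and Gronwall's lemma give
\begin{equation}\label{Lb}
\E\big[L_s^\e(\psi)^2\,\big|\,\F_s\big]\lesssim\|\psi\|_{H^{-1}}^2 .
\end{equation}
By the Riesz representation theorem, there is an $\F_s$-measurable $\Theta_s^\e$, supported in $\overline B$, with
\begin{equation}\label{Th}
\E[L_s^\e(\psi)|\F_s]=\langle\Theta_s^\e,\psi\rangle,\qquad\|\Theta_s^\e\|_{H^1}\le C\quad\text{a.s.}
\end{equation}

\medskip
\noindent{\bf Step 2.} \emph{The limit of $L_s^\e$.} Let $\psi$ be deterministic. By locality we may assume that it is supported in $B$. Then $w$ and its Picard iterates are supported in $B'=B_{R+2t+2}$ up to time $t$. We claim that
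\begin{equation}\label{UI}
\lim_{K\to\infty}\limsup_{\e\to0}\,\E\int_0^t\!\!\int_{B'}(|w|-K)_+^2=0 .
\end{equation}
The function $h^{s,\psi}$ has this property. The property is preserved by sums, by multiplication with uniformly bounded fields, and by mean square limits that are uniform in $\e$. It is also preserved by $\G_\e$. To see this, clip the integrand at a high level, replace $\G_\e$ by $\G_\e^M$ using \eqref{iso} and \eqref{appr}, and apply \eqref{four}. The Picard iterates of \eqref{lin} converge uniformly in $\e$, so \eqref{UI} follows.

Let $u^\tau$ solve \eqref{mild} with $m+\tau h^{s,\psi}$ in place of $m$. The difference $u^\tau-u$ is supported in $B'$ up to time $t$, and $\E\|u^\tau(r)-u(r)\|_2^2\lesssim\tau^2$ for $r\le t$. Put
\[
a^\tau=\int_0^1\sigma'\big(u+\vartheta(u^\tau-u)\big)d\vartheta,\qquad e^\tau=\tau^{-1}(u^\tau-u)-w .
\]
Then $e^\tau=\G_\e\big(a^\tau e^\tau+(a^\tau-\sigma'(u))w\big)$. The function $\sigma'$ is bounded and uniformly continuous. Hence \eqref{UI} and Gronwall's lemma show that $\limsup_{\e\to0}\E\|e^\tau(t)\|_2^2\to0$ as $\tau\to0$. Since $\nabla F$ is also bounded and uniformly continuous, we obtain
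\[
\lim_{\tau\to0}\limsup_{\e\to0}\,\E\Big|\frac{X_\e(u^\tau(t))-X_\e(u(t))}\tau-L_s^\e(\psi)\Big|=0 .
\]
By Theorem \ref{MAIN}(ii), the quotient converges in $L^1(\Omega)$ to $\tau^{-1}(\Lambda[m+\tau h^{s,\psi}]-\Lambda[m])$ as $\e\to0$. These deterministic quotients are therefore Cauchy as $\tau\to0$, and $L_s^\e(\psi)$ converges in $L^1(\Omega)$ to their limit. By \eqref{Lb}, the limit is a bounded linear functional of $\psi\in H^{-1}$. This gives the function $\Theta_s$ of the theorem, supported in $\overline B$, and
\begin{equation}\label{Lc}
L_s^\e(\psi)\to\langle\Theta_s,\psi\rangle\quad\text{in }L^1(\Omega).
\end{equation}
Combine \eqref{Th}, \eqref{Lc} and Rellich's theorem. We find a $p_0>2$ such that
\begin{equation}\label{Thc}
\|\Theta_s^\e\|_{p_0}\le C\ \text{ a.s.},\qquad\E\|\Theta_s^\e-\Theta_s\|_{p_0}^p\to0\quad\text{for all }p<\infty .
\end{equation}

\medskip
\noindent{\bf Step 3.} \emph{The Malliavin--Stein bound.} For fixed $\e$, we may replace $\sigma(u)$ by $\1_B\sigma(u)$ without changing $X_\e(u(t))$. The equation then has a Lipschitz Hilbert--Schmidt coefficient on $L^2(B)$. Differentiating its Picard iterates as in \cite[Section 2.2]{Nua} shows that $Y_\e\in\mathbb D^{1,2}$, and that for almost every $s\le t$,
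\[
\langle D_sY_\e,e\rangle=\lambda_\e^{-1}L_s^\e\big(\1_BZ_s\T_{q_\e}e\big),\qquad e\in L^2(\R^d).
\]
By linearity and \eqref{Lb}, this identity extends to $\F_s$-measurable $e$. From \eqref{Th} we get $v_s=\E[D_sY_\e|\F_s]=\lambda_\e^{-1}\T_{q_\e}(Z_s\Theta_s^\e)$. Therefore
\begin{equation}\label{DYv}
\int_0^t\langle D_sY_\e,v_s\rangle ds=\int_0^tL_s^\e(\psi_s^\e)ds,\qquad\psi_s^\e=\1_BZ_s\,\gamma^\e*(Z_s\Theta_s^\e).
\end{equation}

Choose $p_1$ with $2/p_1+1/p_0=1/2$. By \eqref{young} and H\"older's inequality, every $\Theta$ supported in $\overline B$ satisfies
\[
\|Z_s\,\gamma^\e*(Z_s\Theta)\|_{L^2(B)}\lesssim\|Z_s\|^2_{L^{p_1}(B)}\|\Theta\|_{p_0}.
\]
Together with \eqref{Zp} and \eqref{Thc}, this bounds $\psi_s^\e$ in $L^2(\Omega;L^2(B))$, uniformly in $s$ and $\e$. It also allows us to replace $\Theta_s^\e$, with an arbitrarily small error, by a fixed function in $C_c(B)$ that is close to $\Theta_s$ in $L^{p_0}$. Lemma \ref{cov} then shows that, for every $\varphi\in C_c(B)$,
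\[
\langle\psi_s^\e,\varphi\rangle\to\langle\psi_s,\varphi\rangle\ \text{ in }L^1(\Omega),\qquad
\psi_s=\1_B\,\nu(s)\,\gamma_0*(\nu(s)\Theta_s).
\]
The embedding $L^2(B)\subset H^{-1}(\R^d)$ is compact, so $\E\|\psi_s^\e-\psi_s\|_{H^{-1}}\to0$. By \eqref{Lb} and \eqref{Lc},
\[
L_s^\e(\psi_s^\e)\to\langle\Theta_s,\psi_s\rangle=\mathcal B_s(\Theta_s,\Theta_s)\quad\text{in }L^1(\Omega).
\]
By dominated convergence in $s$, the random variable \eqref{DYv} converges to $\Sigma^2$ in $L^1(\Omega)$. Its expectation is the variance of $Y_\e$, and \eqref{stein} completes the proof. \qed

\section{The kinetic limit}\label{sec4}

\subsection{Picard approximation of the kinetic equation}

We first construct the vectors $g^n$ for all $n$ on one probability space. If $\beta>2$, let $\mathcal W$ and $\mathcal W'$ be independent white noises on $\Xi$. Set $g_j^n=g^n(z_j)$, where
\[
g^n(z)=\int_\Xi\sqrt{n(\xi)}\,\big(\cos(\xi\cdot z)\mathcal W(d\xi)+\sin(\xi\cdot z)\mathcal W'(d\xi)\big).
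\]
These fields are jointly stationary in $z$.

If $\beta=2$, the triangle inequality shows that $\alpha_{jl}>\alpha$ is an equivalence relation between $j$ and $l$, for each $\alpha<1$. So there are jointly Gaussian white noises $\mathcal W_j$ on $\Xi$ such that $\mathcal W_j$ and $\mathcal W_l$ coincide on $\{\alpha<\alpha_{jl}\}$ and are independent on its complement. Set $g_j^n=\int\sqrt n\,d\mathcal W_j$. In both cases,
\begin{equation}\label{coup}
\E|g_j^n-g_j^{n'}|^2=\|\sqrt n-\sqrt{n'}\|_{L^2(\Xi)}^2 .
\end{equation}

\begin{lemma}\label{hell}
Let $\Q$ and $\Q^*$ be built from Lipschitz coefficients $\sigma$ and $\sigma^*$. There is a constant $C$, independent of these coefficients, such that
\[
\big\|\sqrt{\Q(a,n)}-\sqrt{\Q^*(a',n')}\big\|^2_{L^2(\Xi)}\le C\,\E\big|\sigma(a+g_1^n)-\sigma^*(a'+g_1^{n'})\big|^2 .
\]
\end{lemma}

\begin{proof}
Let $\beta>2$. The fields $Y=\sigma(a+g^n(\cdot))$ and $Y^*=\sigma^*(a'+g^{n'}(\cdot))$ are jointly stationary and continuous in mean square. For a linear combination $H$ of the two, let $S_H$ be the spectral measure of $z\mapsto\E[H(0)H(z)]$. For almost every $\xi$, the map $H\mapsto(f*S_H)(\xi)$ is a nonnegative quadratic form. Its square root is a seminorm, so
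\[
\big|\sqrt{f*S_Y}-\sqrt{f*S_{Y^*}}\big|^2\le f*S_{Y-Y^*}.
\]
Divide by $2|\xi|^2$ and integrate. The result is at most $\frac12[|\xi|^{-1},q]$ times the total mass of $S_{Y-Y^*}$. The bracket is finite by \eqref{scal}, and the mass is $\E|Y(0)-Y^*(0)|^2$.

Let $\beta=2$. Then $\Gamma_\alpha(a,n)^{1/2}$ is the $L^2$ norm of the conditional expectation of $\sigma(a+g_1^n)$, given the restriction of $\mathcal W_1$ to $[0,\alpha]\times\mathbb S^{d-1}$. Conditional expectation is a contraction, and $\Xi$ has finite measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}{\rm(i)}]
By Lemma \ref{hell} and \eqref{coup}, the map $(a,\sqrt n)\mapsto\sqrt{\Q(a,n)}$ is Lipschitz from $\R\times L^2(\Xi)$ to $L^2(\Xi)$. In particular, the integrand in \eqref{defT} has a jointly measurable version, and $\mathcal T$ preserves the class of functions in the statement. Fix $R$ and put
\[
\mathrm d_t(n,n')=\big\|\sqrt{n(t)}-\sqrt{n'(t)}\big\|_{L^2(B_{R-t}\times\Xi)} .
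\]
For nonnegative $P$ and $P'$ we have
\begin{equation}\label{mink}
\Big|\Big(\int P\,ds\Big)^{1/2}-\Big(\int P'ds\Big)^{1/2}\Big|^2\le\int\big|\sqrt P-\sqrt{P'}\big|^2ds .
\end{equation}
For fixed $\xi$, the translation $x\mapsto x-(t-s)\omega_\xi$ maps $B_{R-t}$ into $B_{R-s}$. Hence
\[
\mathrm d_t(\mathcal Tn,\mathcal Tn')^2\le C\int_0^t\mathrm d_s(n,n')^2ds .
\]
Uniqueness follows from Gronwall's lemma. Iterating the inequality also shows that $n^{(0)}=0$, $n^{(j+1)}=\mathcal Tn^{(j)}$ converge to a solution $n$, in the sense that
\begin{equation}\label{pick}
\sup_{t\le T}\big\|\sqrt{n^{(j)}(t)}-\sqrt{n(t)}\big\|_{L^2(B_R\times\Xi)}\xrightarrow{j\to\infty}0\qquad\text{for all }R,T. \qedhere
\end{equation}
\end{proof}

\subsection{Proof of the main theorem}

We write $w_\e\leadsto(a,n)$ if $X_\e(w_\e)\to\Lambda(a,n)$ in $L^1(\Omega)$ for every observable. The Cauchy--Schwarz inequality and \eqref{coup} give the following continuity property.

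\smallskip
\noindent{\bf(C)} Let $\phi$ be supported in $B_R$, and let all $|p_j|\le1$. Then $X_\e$ maps $L^2(\Omega\times B_{R+1})$ to $L^1(\Omega)$ and is Lipschitz on bounded sets, uniformly in $\e$. Also, $\Lambda(a,n)$ is a function of $(a,\sqrt n)\in L^2(B_R)\times L^2(B_R\times\Xi)$ that is Lipschitz on bounded sets.
\smallskip

The next proposition passes to the limit in one Picard step.

\begin{proposition}\label{step}
Let $w_\e$ be predictable, with $\sup_{\e,\,s\le t}\E\|w_\e(s)\|^2_{L^2(B_R)}<\infty$ for all $R$. Let $n\ge0$ be measurable, and suppose that $w_\e(s)\leadsto(m(s),n(s))$ for every $s\le t$. Then
\[
m(t)+\G_\e\sigma(w_\e)(t)\leadsto\big(m(t),(\mathcal Tn)(t)\big).
\]
\end{proposition}

\begin{proof}
Fix an observable with $\phi$ supported in $B_R$, and put $B=B_{R+t+1}$.

\medskip
\noindent{\bf Step 1.} \emph{Truncation.} Let $\sigma_K=(-K)\vee(\sigma\wedge K)$, and set
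\[
Z=\1_B\,\sigma_K(w_\e),\qquad v=\G_\e^MZ(t).
\]
Apply the hypothesis to $F=(\sigma-\sigma_K)^2$ and use dominated convergence. We get
\[
\lim_{K\to\infty}\lim_{\e\to0}\int_0^t\E\|(\sigma-\sigma_K)(w_\e(s))\|^2_{L^2(B)}ds=0 .
\]
By \eqref{loc} and \eqref{appr}, the distance from $v$ to $\G_\e\sigma(w_\e)(t)$ in $L^2(\Omega\times B_{R+1})$ therefore tends to zero if we let $\e\to0$, then $M\to\infty$, and then $K\to\infty$.

For $x\in B_R$, define $\wt n(x,\xi)$ by \eqref{defT} at time $t$, with $\sigma_K$ in place of $\sigma$ and with the following changes.
\begin{itemize}
\item In case {\bf(a)}, replace $f$ by $\wt f=\chi_M^2f$ and multiply by $\1_{\{|\xi|\le M\}}$.
\item In case {\bf(b)}, multiply by $b_M=(\log2)^{-1}\int_1^2\chi_M(\varrho)^2\varrho^{-1}d\varrho$, which tends to $1$.
\item In case {\bf(c)}, make no further change.
\end{itemize}
Then $\sqrt{\wt n}\to\sqrt{(\mathcal Tn)(t)}$ in $L^2(B_R\times\Xi)$. For $M\to\infty$ this is dominated convergence, and for $K\to\infty$ it follows from Lemma \ref{hell} and \eqref{mink}. We may also approximate $m(t)$ in $L^2(B_{R+1})$ by a function $a\in C_c(\R^d)$. By {\bf(C)}, it is enough to prove that, for fixed $K$, $M$ and $a$,
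\begin{equation}\label{goal}
X_\e(a+v)\to\Lambda(a,\wt n)\quad\text{in }L^1(\Omega).
\end{equation}
For the rest of the proof, $\Gamma$ and $S$ are built from $\sigma_K$ and are evaluated at $(m(s,y),n(s,y,\cdot))$.

\medskip
\noindent{\bf Step 2.} \emph{Convergence of the brackets.} Fix $c\in\R^N$ and put $H_r^\iota=\sum_jc_jG_r^\iota(\cdot+p_j)$. For each $x$, the sum $\sum_jc_jv(x+p_j)$ is the value at $s=t$ of the martingale
\[
\mathcal M_s(x)=\sum_\iota\int_0^s\big\langle\T_{q^\iota}\big(H^\iota_{t-s'}(x-\cdot)Z_{s'}\big),dW_{s'}\big\rangle .
\]
Let $Q_\e(x)=\langle\mathcal M(x)\rangle_t$. By \eqref{small}, $Q_\e\le C$. We claim that
\begin{equation}\label{QV}
Q_\e\to Q:=\sum_{j,l}c_jc_l\int_\Xi A_{jl}(\xi)\,\wt n(\cdot,\xi)d\xi\quad\text{in }L^2(\Omega\times B_R).
\end{equation}

Write $h=h_\iota$ and $r=t-s$. The noise $\T_{q^\iota}W$ has spatial covariance $\theta_\e h^{-2}\wt\gamma(\cdot/h)$. Hence
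\begin{equation}\label{Qe}
Q_\e=\sum_{j,l}c_jc_l\sum_\iota\theta_\e\int_0^tds\int dz\;\wt\gamma(z)\;\mathcal K*\mathcal Y,
\end{equation}
where
\[
\mathcal K(y)=h^{d-2}G^\iota_r(y+p_j)\,G^\iota_r(y+p_l-hz),\qquad\mathcal Y(y)=Z_s(y)Z_s(y+hz).
\]
With $p=p_l-p_j-hz$, we have
\begin{equation}\label{Khat}
\wh{\mathcal K}(k)=e^{\ii k\cdot p_j}(2\pi)^{-d}h^{d-2}\int\wh G_r^\iota(\xi)\,\wh G_r^\iota(\xi-k)\,e^{\ii\xi\cdot p}d\xi .
\end{equation}
The fields $\mathcal Y$ are bounded by $K^2$ and supported in $B$. Also $\|\mathcal K\|_1\le h^{d-2}\|G^\iota_r\|_2^2$ and $\wt\gamma\in L^1$. These bounds justify dominated convergence in the parameters of \eqref{Qe}.

We use the following consequence of Plancherel's theorem. Suppose that $\wh{\mathcal K}\to\kappa$ uniformly, where $\kappa$ is bounded and vanishes at infinity. Suppose also that $\wh{\mathcal Y}(k)\to\wh{\mathcal Y}_0(k)$ in probability for each $k$, where $\mathcal Y_0$ is a bounded function supported in $B$. Then
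\begin{equation}\label{cpt}
\mathcal K*\mathcal Y\to\T_\kappa\mathcal Y_0\quad\text{in }L^2(\Omega\times\R^d).
\end{equation}
Indeed, high frequencies are controlled by the decay of $\kappa$, and bounded frequencies by dominated convergence.

The condition on $\mathcal Y$ comes from the hypothesis of the proposition, applied with the pattern $(0,hz)$, with $F(y_1,y_2)=\sigma_K(y_1)\sigma_K(y_2)$, and with the real and imaginary parts of $\1_B(y)e^{-\ii k\cdot y}$ as weights. The shift of the indicator $\1_B$ by $hz$ is negligible. In computing $\kappa$ we may drop the factor $e^{\ii k\cdot p_j}$ from \eqref{Khat}, because $p_j\to0$ and $\kappa$ vanishes at infinity.

\smallskip
\emph{Case} {\bf(a)}. Here $h=\e$, $p/h=z_l-z_j-z$ and $\mathcal Y_0=\1_B\Gamma_z$. After the substitution $\xi\to\xi/h$, the quantity $h^{d-2}\int\cdots d\xi$ in \eqref{Khat} becomes $I_{h,p}(k)$, with both amplitudes equal to $|\xi|^{-1}\1_{\{|\xi|\le M\}}$. This function is in $L^2$ because $d\ge3$. By Lemma \ref{OSC}, \eqref{cpt} and the symmetry $\xi\to-\xi$, the limit of $\mathcal K*\mathcal Y$ at $x\in B_R$ is
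\[
(2\pi)^{-d}\int_{|\xi|\le M}\frac{\cos\big(\xi\cdot(z_l-z_j-z)\big)}{2|\xi|^2}\,\Gamma_z(s,x-r\omega_\xi)\,d\xi .
\]
The function $z\mapsto\wt\gamma(z)\Gamma_z$ is even, and its Fourier transform is $(2\pi)^d\wt f*S$. Integrating against $\wt\gamma(z)dz$ therefore gives
\begin{equation}\label{lima}
\int_{|\xi|\le M}A_{jl}(\xi)\,\frac{(\wt f*S_{s,x-r\omega_\xi})(\xi)}{2|\xi|^2}\,d\xi .
\end{equation}
Integrating in $s$ proves \eqref{QV}.

\smallskip
\emph{Case} {\bf(b)}. Write $\theta_\e\sum_\iota=\theta_\e J\int_0^1d\alpha$ with $\iota=\lfloor\alpha J\rfloor$, and note that $\theta_\e J\to1/\log2$. Fix $z\ne0$ and $\alpha\in(0,1)\setminus\{\alpha_{jl}\}$. Then $h=\e^{\alpha+o(1)}$. So $(0,hz)$ is a pattern with exponent $\alpha$, and $\mathcal Y_0=\1_B\Gamma_\alpha$.

If $\alpha>\alpha_{jl}$, then $|p|/h\to\infty$, and Lemma \ref{OSC} gives $\kappa=0$. If $\alpha<\alpha_{jl}$, then $p/h\to-z$. In this case the computation of {\bf(a)} applies with $z_l-z_j=0$ and $S=\Gamma_\alpha\delta_0$. Since $\wt f=c_\beta\chi_M^2|\xi|^{2-d}$, the expression \eqref{lima} becomes
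\[
\frac{c_\beta}2\,b_M\log2\int_{\mathbb S^{d-1}}\Gamma_\alpha(s,x-r\omega)\,d\omega .
\]
Integrating in $\alpha$ and $s$ proves \eqref{QV}.

\smallskip
\emph{Case} {\bf(c)}. Here $p=p_l-p_j-\e z$ and $\mathcal Y_0=\1_B\Gamma_1$. We apply \eqref{cpt} to $\theta_\e\mathcal K$. For $\mu\in\mathbb Z$, let $a_\mu=|\xi|^{-1}\1_{\{2^\mu\le|\xi|<2^{\mu+1}\}}$. Split both factors in \eqref{Khat} into dyadic shells and rescale. The integral becomes
\[
\sum_{\mu=0}^{J-1}\ \sum_{\mu'=-\mu}^{J-1-\mu}I^{\mu'}_{2^{-\mu},p}(k),
\]
where $I^{\mu'}$ is the integral of Lemma \ref{OSC} with amplitudes $a_0$ and $a_{\mu'}$. We have
\[
|I^{\mu'}|\le\min\big(\|a_0\|_1\|a_{\mu'}\|_\infty,\ \|a_0\|_\infty\|a_{\mu'}\|_1\big)\lesssim2^{-|\mu'|}.
\]
Take $\mu=\lfloor\alpha J\rfloor$ with $\alpha\in(0,1)$. Then $2^\mu|p|\to0$ if $\alpha<\alpha_{jl}$, and $2^\mu|p|\to\infty$ if $\alpha>\alpha_{jl}$. Also $a_0a_{\mu'}=0$ for $\mu'\ne0$. By Lemma \ref{OSC} and dominated convergence in $(\alpha,\mu')$,
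\[
\theta_\e\wh{\mathcal K}(k)\to\frac{\alpha_{jl}}{2(2\pi)^2}\int_{\mathbb S^1}\cos(rk\cdot\omega)\,d\omega\qquad\text{uniformly in }k .
\]
The limit vanishes at infinity, again by Lemma \ref{OSC}. Since $\int\wt\gamma=1$ and $c_\beta=(2\pi)^{-2}$, this proves \eqref{QV}.

\medskip
\noindent{\bf Step 3.} \emph{Exponential martingales.} Put
\[
\mathcal E_s(x)=\exp\big(\ii\mathcal M_s(x)+\tfrac12\langle\mathcal M(x)\rangle_s\big).
\]
These martingales are uniformly bounded. Let $\psi$ be a bounded complex function supported in $B_R$. It\^o's formula and the stochastic Fubini theorem give
\[
\int\psi(x)(\mathcal E_t(x)-1)dx=\ii\sum_\iota\int_0^t\big\langle\T_{q^\iota}(Z_s\Phi_s^\iota),dW_s\big\rangle,
\]
where $\Phi^\iota_s(y)=\int\psi(x)\mathcal E_s(x)H^\iota_{t-s}(x-y)dx$. We have $|\wh H_r^\iota|\le t\sum_j|c_j|$. So Plancherel's theorem gives $\|\Phi^\iota_s\|_2\lesssim\|\psi\mathcal E_s\|_2\lesssim1$. By \eqref{small},
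\begin{equation}\label{LLN}
\E\Big|\int\psi(\mathcal E_t-1)\Big|^2\lesssim K^2\sum_\iota\|q^\iota\|_\infty^2\to0 .
\end{equation}
Now let $\psi=\phi\,e^{\ii a\sum_jc_j}$. Since $e^{\ii\mathcal M_t}=\mathcal E_te^{-Q_\e/2}$,
\[
\int\psi\big(e^{\ii\mathcal M_t}-e^{-Q/2}\big)=\int\psi e^{-Q/2}(\mathcal E_t-1)+\int\psi\,\mathcal E_t\big(e^{-Q_\e/2}-e^{-Q/2}\big).
\]
Both terms tend to zero in $L^2(\Omega)$, by \eqref{LLN} and \eqref{QV}. Moreover $a(x+p_j)\to a(x)$ uniformly, and $Q(x)$ is the variance of $c\cdot g^{\wt n(x)}$. This proves \eqref{goal} for $F(y)=e^{\ii c\cdot y}$, and hence for trigonometric polynomials.

For a general $F$ and $\eta>0$, there is a trigonometric polynomial $P$ with
\[
|F(y)-P(y)|\le\eta(1+|y|^4)\qquad\text{for all }y\in\R^N .
\]
To find it, cut $F$ off smoothly outside a large ball, extend it periodically, and apply Fej\'er's theorem. The fourth moments of $v(x)$ are bounded by \eqref{four}. Those of $g^{\wt n(x)}$ are bounded as well, because $Q\le C$. Letting $\eta\to0$ proves \eqref{goal}.
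\end{proof}

\begin{proof}[Proof of Theorem \ref{MAIN}{\rm(ii)} and {\rm(iii)}]
Translations are continuous in $L^2_{\rm loc}$, so $u_\e^{(0)}(t)=m(t)\leadsto(m(t),0)$. By Proposition \ref{step} and induction,
\[
u_\e^{(j)}(t)\leadsto\big(m(t),n^{(j)}(t)\big)\qquad\text{for all }j\text{ and }t .
\]
Part (ii) now follows from \eqref{pic}, \eqref{pick} and {\bf(C)}.

Assume {\bf(H)}, and put $\pi_\e(x)=\E F(u_\e(t,x+p_1),\dots,u_\e(t,x+p_N))$. The noise is stationary. So replacing $x$ by $x+y$ in $\pi_\e$ has the same effect as translating $m$ by $y$. By \eqref{mom} and \eqref{stab}, the functions $\pi_\e$ are uniformly bounded and equicontinuous. By (ii), they converge weakly to $x\mapsto\E F(m(t,x)+g^{n(t,x)})$. Hence this function has a continuous version, and $\pi_\e$ converges to it at every point.

The choice $F(y)=y_jy_l$ gives the continuous version of the covariance. The choices $F(y)=\cos(c\cdot y)$ and $F(y)=\sin(c\cdot y)$ then give convergence of the characteristic functions at every $x$. This proves (iii).
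\end{proof}

\subsection{Proof of the technical lemma}

\begin{proof}[Proof of Lemma \ref{OSC}]
Both integrals are bounded by $\|a\|_2\|b\|_2$. So we may assume that $a,b\in C_c^\infty(\R^d\setminus\{0\})$. We use the following form of the Riemann--Lebesgue lemma.

\smallskip
\noindent$(*)$ Let $O$ be an open set of full measure. Suppose that $\psi_j\to\psi$ in $C^2_{\rm loc}(O)$, where the functions are real and $\nabla\psi\ne0$ almost everywhere. If $c_j\to c$ in $L^1$ and $\tau_j\to\infty$, then $\int c_je^{\ii\tau_j\psi_j}\to0$.
\smallskip

To prove $(*)$, approximate $c$ in $L^1$ by a smooth function with compact support in $O\cap\{\nabla\psi\ne0\}$, and integrate by parts once.

Write $\omega_\xi=\xi/|\xi|$. For $e\ne0$, the gradient of $\xi\mapsto e\cdot\omega_\xi$ vanishes only on the line $\R e$. This line is a null set because $d\ge2$. Applying $(*)$ along subsequences on which $k/|k|$ converges shows that $I^z(k)\to0$ as $|k|\to\infty$.

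For the uniform convergence, take any sequence $(h,p,k)$ with $h\to0$ and $p\to0$. We may pass to subsequences freely. Put $P=hk$. If $|P|\to\infty$, then $I_{h,p}(k)$ eventually vanishes and $I^z(k)\to0$, so there is nothing to prove.

Assume then that $P\to P_0$. The amplitude $a(\xi)b(\xi-P)$ converges in $L^1$. Expanding the sines gives four exponentials. Their phases are
\[
h^{-1}\big(p\cdot\xi\pm r(|\xi|+|\xi-P|)\big)\qquad\text{and}\qquad h^{-1}\big(p\cdot\xi\pm r(|\xi|-|\xi-P|)\big),
\]
with coefficients $-\frac14$ for the first pair and $\frac14$ for the second. Away from $0$ and $P_0$, the gradient of $|\xi|+|\xi-P_0|$ vanishes only on the segment joining these two points. So the first pair contributes nothing in the limit, by $(*)$.

If $P_0\ne0$, the gradient of $|\xi|-|\xi-P_0|$ vanishes only on the line $\R P_0$, and the second pair also tends to zero. This is the asserted limit, since $|k|\to\infty$.

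If $P_0=0$, we write the second pair of phases as
\[
\frac ph\cdot\xi\pm r\int_0^1k\cdot\omega_{\xi-\vartheta P}\,d\vartheta,
\]
and put $\tau=|k|+|p|/h$. Suppose first that $\tau$ stays bounded. Then we may assume $k\to k_0$, and we are in the case $p/h\to z$. By dominated convergence, both $I_{h,p}(k)$ and $I^z(k)$ tend to $I^z(k_0)$.

Suppose finally that $\tau\to\infty$. After division by $\tau$, the phases converge in $C^2_{\rm loc}(\R^d\setminus\{0\})$ to
\[
e'\cdot\xi\pm r\,e\cdot\omega_\xi,\qquad|e|+|e'|=1 .
\]
If $e'\ne0$, the radial derivative $e'\cdot\omega_\xi$ is nonzero almost everywhere. If $e'=0$, the gradient vanishes only on $\R e$. In both cases $(*)$ gives $I_{h,p}(k)\to0$. This is again the asserted limit, because either $|p|/h\to\infty$ or $|k|\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKR} G. Bal, T. Komorowski and L. Ryzhik: Asymptotics of the solutions of the random Schr\"odinger equation. \emph{Arch. Ration. Mech. Anal.} 200 (2011).

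\bibitem{BS} R. M. Balan and W. D. Stephenson: Gaussian fluctuations for the stochastic wave equation with drift. arXiv:2609.21258.

\bibitem{BNZ} R. Bola\~nos Guerrero, D. Nualart and G. Zheng: Averaging 2d stochastic wave equation. \emph{Electron. J. Probab.} 26 (2021).

\bibitem{CSZ} F. Caravenna, R. Sun and N. Zygouras: Universality in marginally relevant disordered systems. \emph{Ann. Appl. Probab.} 27 (2017).

\bibitem{CKNP} L. Chen, D. Khoshnevisan, D. Nualart and F. Pu: Central limit theorems for spatial averages of the stochastic heat equation via Malliavin--Stein's method. arXiv:2008.02408.

\bibitem{CD} D. Conus and R. C. Dalang: The non-linear stochastic wave equation in high dimensions. \emph{Electron. J. Probab.} 13 (2008).

\bibitem{Dal} R. C. Dalang: Extending the martingale measure stochastic integral with applications to spatially homogeneous s.p.d.e.'s. \emph{Electron. J. Probab.} 4 (1999).

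\bibitem{DM} R. C. Dalang and C. Mueller: Some non-linear s.p.d.e.'s that are second order in time. \emph{Electron. J. Probab.} 8 (2003).

\bibitem{DQ} R. C. Dalang and L. Quer-Sardanyons: Stochastic integrals for spde's: a comparison. \emph{Expo. Math.} 29 (2011).

\bibitem{DNZ} F. Delgado-Vences, D. Nualart and G. Zheng: A central limit theorem for the stochastic wave equation with fractional noise. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020).

\bibitem{DH} Y. Deng and Z. Hani: Full derivation of the wave kinetic equation. \emph{Invent. Math.} 233 (2023).

\bibitem{DG} A. Dunlap and Y. Gu: A forward-backward SDE from the 2D nonlinear stochastic heat equation. \emph{Ann. Probab.} 50 (2022).

\bibitem{Eb1} M. Ebina: Central limit theorems for nonlinear stochastic wave equations in dimension three. arXiv:2206.12957.

\bibitem{Eb2} M. Ebina: Central limit theorems for stochastic wave equations in high dimensions. arXiv:2308.05716.

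\bibitem{EY} L. Erd\H os and H.-T. Yau: Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation. \emph{Comm. Pure Appl. Math.} 53 (2000).

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis: Regularity of the moments of the solution of a transport equation. \emph{J. Funct. Anal.} 76 (1988).

\bibitem{GL} Y. Gu and J. Li: Fluctuations of a nonlinear stochastic heat equation in dimensions three and higher. \emph{SIAM J. Math. Anal.} 52 (2020).

\bibitem{GRZ} Y. Gu, L. Ryzhik and O. Zeitouni: The Edwards--Wilkinson limit of the random heat equation in dimensions three and higher. \emph{Comm. Math. Phys.} 363 (2018).

\bibitem{GKO} M. Gubinelli, H. Koch and T. Oh: Renormalization of the two-dimensional stochastic nonlinear wave equations. \emph{Trans. Amer. Math. Soc.} 370 (2018).

\bibitem{HNV} J. Huang, D. Nualart and L. Viitasaari: A central limit theorem for the stochastic heat equation. \emph{Stochastic Process. Appl.} 130 (2020).

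\bibitem{LM} R. Li and D. Milesis: Gaussian fluctuations of measurable observables of stochastic partial differential equations. arXiv:2612.17288.

\bibitem{NP} I. Nourdin and G. Peccati: \emph{Normal Approximations with Malliavin Calculus}. Cambridge University Press, 2012.

\bibitem{Nua} D. Nualart: \emph{The Malliavin Calculus and Related Topics}, second edition. Springer, 2006.

\bibitem{OOR} T. Oh, M. Okamoto and T. Robert: A remark on triviality for the two-dimensional stochastic nonlinear wave equation. \emph{Stochastic Process. Appl.} 130 (2020).

\bibitem{RPK} L. Ryzhik, G. Papanicolaou and J. B. Keller: Transport equations for elastic and other waves in random media. \emph{Wave Motion} 24 (1996).

\bibitem{Tao} R. Tao: Gaussian fluctuations of a nonlinear stochastic heat equation in dimension two. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 12 (2024).

\end{thebibliography}

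\end{document}
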